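\documentclass[10pt,a4paper,oneside]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}
\hypersetup{colorlinks=true,linkcolor=blue,citecolor=blue,linktocpage=true}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\even}{\mathrm{even}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\vol}{vol}

\title[Heat kernel gradient bounds in step two]{Heat kernel gradient bounds on infinite dimensional groups of step two}
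\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Nilpotent groups of step two, and their hypoelliptic Brownian motions, can be defined over a Hilbert space. We prove that the heat semigroup of such a group satisfies $|\nabla P_tf|\le K_mP_t|\nabla f|$, where $K_m$ is polynomial in the dimension $m$ of the second layer and depends neither on the first layer nor on the bracket. As an application, we obtain the logarithmic Sobolev inequality with the horizontal gradient on every infinite dimensional Heisenberg-like group with finite dimensional center. Free groups show that the dependence on $m$ cannot be removed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The heat semigroup of a Euclidean space satisfies $|\nabla P_tf|\le P_t|\nabla f|$. This bound implies the Gaussian logarithmic Sobolev inequality, and since neither statement involves the dimension, both pass to Wiener space. On a Carnot group with its horizontal gradient there is no lower Ricci bound to rely on, and one asks instead for a constant $K$ such that
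\begin{equation}\label{eq:grad}
|\nabla P_tf|\le K\,P_t|\nabla f|.
\end{equation}
The weaker inequalities with $(P_t|\nabla f|^q)^{1/q}$, $q>1$, on the right were proved by Driver and Melcher \cite{DM05} for the Heisenberg group and by Melcher \cite{Mel08} for general Carnot groups. They give a Poincar\'e inequality, but not a logarithmic Sobolev inequality. H.-Q.~Li \cite{Li06} proved \eqref{eq:grad} on the Heisenberg group, see also \cite{BBBC08}. It was later extended to H-type groups \cite{Eld10,HL10}, to nonisotropic Heisenberg groups \cite{Zha21} and to the free group of step two with three generators \cite{MZ24}. These extensions rest on precise estimates of the heat kernel of the group in question.

Infinite dimensional Heisenberg-like groups were introduced by Driver and Gordina \cite{DG08}. They are central extensions of an abstract Wiener space by a space of finite dimension $m$. Their hypoelliptic heat kernel measures are quasi-invariant and satisfy reverse Poincar\'e and reverse logarithmic Sobolev inequalities \cite{BGM13}, and they are smooth \cite{DEM16}. The direct inequalities need constants that stay bounded along finite dimensional approximations. For $m=1$, Gordina and Luo \cite{GL22} obtained the logarithmic Sobolev inequality in this way, and Baudoin, Gordina and Sarkar \cite{BGS24} showed that the constant in \eqref{eq:grad} is independent of the dimension. Both arguments use that the approximating groups are quotients of products of three dimensional Heisenberg groups. This fails in general for $m\geq2$, because several skew-symmetric forms cannot be put in normal form simultaneously. To our knowledge, both inequalities have remained open on Heisenberg-like groups with $m\geq 2$. For related results, see \cite{BCH20}, where the gradient is enlarged by a vertical term, and \cite{BZ26}, which treats uniformity of volume doubling.

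Our starting point is the work of Grong, Nilssen and Schmeding \cite{GNS22} on rough paths in Hilbert spaces. They use that the squared Carnot-Carath\'eodory distance to a vertical element with singular values $\sigma_1\geq\sigma_2\geq\cdots$ equals $4\pi\sum_jj\sigma_j$, see also \cite[Appendix~A]{RS17}. Loops of different frequencies do not interact, and the $j$-th frequency costs a factor $j$, whatever the dimension of the ambient space. Estimates built on this fact survive the passage from finite dimensional subspaces to the Hilbert space. We apply the same principle to a Brownian path. When the center has dimension $m$, some combination of the first $O(m)$ frequencies in a given plane does not interact with the components of the path outside that plane. A loop placed there moves the endpoint vertically at a cost of order $m$. This one estimate will replace the precise asymptotics of the heat kernel.

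To state the result, let $E$ be a separable real Hilbert space, of finite or infinite dimension, and let $Z$ be a vector space of dimension $m\geq1$. Let $\omega\colon E\times E\to Z$ be a skew-symmetric Hilbert-Schmidt form whose values span $Z$. We write $g_t$ for the hypoelliptic Brownian motion of the group $G=E\times Z$ with bracket $\omega$, and $P_t$ for its semigroup. Precise definitions are in Section~\ref{sec:framework}.

\begin{theorem}\label{th:main}
There is a universal constant $\kappa$ such that the following holds with $K_m=(2m)^\kappa$. For any $E$ and $\omega$ as above, any $t>0$ and any cylinder function $f$, we have
\begin{equation}\label{eq:main}
|\nabla P_tf|\le K_m\,P_t|\nabla f|\qquad\text{on }G,
\end{equation}
and
\begin{equation}\label{eq:LSI}
\Ent\big(f(g_t)^2\big)\le2K_m^2\,t\,\E|\nabla f(g_t)|^2.
\end{equation}
\end{theorem}

The theorem covers all Heisenberg-like groups of \cite{DG08,BGM13}, and all Carnot groups of step two with a constant that does not depend on their rank or metric. A polynomial dependence on $m$ is necessary. By Proposition~\ref{prop:free}, the best constant in \eqref{eq:main} is at least of order $m^{1/4}$ on free groups, and even the Poincar\'e inequality fails on the group $G^2(E)$ of \cite{GNS22} when $E$ is infinite dimensional. We do not determine the optimal power of $m$.

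The paper is organized as follows. Section~\ref{sec:framework} introduces the groups and the conditional density of the stochastic area. In Section~\ref{sec:criterion} we show that three estimates for this density imply the gradient bound, see Theorem~\ref{th:criterion}, and we derive the logarithmic Sobolev inequality from that bound.

Section~\ref{sec:finite} proves the three estimates in finite dimensions, beginning with the frequency argument in Theorem~\ref{th:loop}. In Section~\ref{sec:Hilbert} we pass to Hilbert spaces by projections, finish the proof of Theorem~\ref{th:main} and discuss second layers of large dimension.

\section{The framework for groups of step two}\label{sec:framework}

\subsection{Groups over a Hilbert space}
We write $\xi\cdot z$ for the pairing of $\xi\in Z^*$ with $z\in Z$, and define skew-symmetric operators $\Omega_\xi$ on $E$ by
$$\langle\Omega_\xi x,y\rangle=\xi\cdot\omega(x,y).$$
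The assumption on $\omega$ means that every $\Omega_\xi$ is Hilbert-Schmidt. The group $G=E\times Z$ has the product and dilations
$$(x,z)(x',z')=\big(x+x',z+z'+\tfrac12\omega(x,x')\big),\qquad\delta_r(x,z)=(rx,r^2z).$$
Its identity is denoted by $0$. For $w\in E$, put
$$Y_w=\omega(x,w)\cdot\partial_z,\qquad X_w=\partial_w+\tfrac12Y_w,\qquad\hat X_w=\partial_w-\tfrac12Y_w,$$
where $\partial_w$ is the partial derivative in $x$ in the direction $w$. The fields $X_w$ are left invariant, the fields $\hat X_w$ are right invariant, and $[X_v,X_w]=\omega(v,w)\cdot\partial_z$. The \emph{horizontal gradient} is the $E$-valued function with $\langle\nabla f,w\rangle=X_wf$.

We give $Z^*$ the norm
$$\|\xi\|_*=\|\Omega_\xi\|_{\mathrm{op}}=\sup\{\xi\cdot\omega(v,v')\,:\,v,v'\text{ orthonormal}\},$$
and write $\|\cdot\|$ for the dual norm on $Z$. We will need the following version of Auerbach's lemma.

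\begin{lemma}\label{lemma:Auerbach}
If $\dim E<\infty$, there are orthonormal pairs $(v_i,v_i')$, $1\le i\le m$, such that the vectors $\omega(v_i,v_i')$ form a basis of $Z$ whose dual basis satisfies $\|\xi_i\|_*\le1$.
\end{lemma}

\begin{proof}
Choose the pairs so that $|\det(\omega(v_1,v_1'),\dots,\omega(v_m,v_m'))|$ is maximal. The maximum is positive since the values of $\omega$ span $Z$. By Cramer's rule, $|\xi_i\cdot\omega(v,v')|\le1$ for every orthonormal pair.
\end{proof}

\subsection{Brownian motion and cylinder functions}
Let $B_t$ be a standard Brownian motion on $E$, which is cylindrical if $\dim E=\infty$. The \emph{hypoelliptic Brownian motion} is
$$g_t=(B_t,z_t),\qquad\xi\cdot z_t=\frac12\int_0^t\langle\Omega_\xi B_s,dB_s\rangle.$$
This makes sense because $\Omega_\xi B_s$ is an $E$-valued Gaussian process. A \emph{cylinder function} is a function
\begin{equation}\label{eq:cyl}
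f(x,z)=\Phi(\langle x,w_1\rangle,\dots,\langle x,w_l\rangle,z),\qquad w_1,\dots,w_l\in E,
\end{equation}
where $\Phi$ is smooth and bounded together with all its derivatives. Its gradient is
\begin{equation}\label{eq:cylgrad}
\nabla f=\sum_{j=1}^l(\partial_j\Phi)w_j+\tfrac12\Omega_{\partial_z\Phi}\,x.
\end{equation}
Hence $f(g_t)$ and $\nabla f(g_t)$ are well-defined random variables. Left translates and dilates of cylinder functions are cylinder functions, and we set
$$P_tf(g)=\E f(gg_t),\qquad P_t|\nabla f|(g)=\E|\nabla f(gg_t)|.$$
Differentiating under the expectation gives
\begin{equation}\label{eq:right}
X_wP_tf(0)=\E\,\hat X_wf(g_t).
\end{equation}
For a random variable $F\geq0$, we write $\Ent(F)=\E[F\log F]-\E F\log\E F$.

\begin{example}
If $\dim E<\infty$, we obtain exactly the Carnot groups of step two with a left invariant sub-Riemannian metric. If $E$ is the Cameron-Martin space of an abstract Wiener space $W$ and $\omega$ is continuous on $W\times W$, then $\omega$ is Hilbert-Schmidt on $E$, see \cite{DG08}. In this case $g_t$ is the Brownian motion on $W\times Z$ studied in \cite{BGM13,DEM16}.
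\end{example}

\subsection{The conditional density of the area}
From now until the end of Section~\ref{sec:finite}, we assume that $E$ is finite dimensional. The process $g_t$ then has generator $\frac12\Delta$, where $\Delta=\sum_iX_{e_i}^2$ for an orthonormal basis $(e_i)$. Write the density of $g_1$ as
$$p(x,z)=\gamma(x)h(x,z),$$
where $\gamma$ is the standard Gaussian density on $E$. Thus $h(x,\cdot)$ is the density of $z_1$ given $B_1=x$. It is smooth and positive, as we will also see in Section~\ref{sec:finite}. We define
$$U(x,z)=\log h(x,0)-\log h(x,z).$$

By the heat equation and scaling, $\Delta p+x\cdot\partial_xp+2z\cdot\partial_zp+(\dim E+2m)p=0$. Substituting $p=\gamma h$ and using $\langle x,\nabla h\rangle=x\cdot\partial_xh$, we get
\begin{equation}\label{eq:PDE}
\Delta h-\langle x,\nabla h\rangle+2z\cdot\partial_zh+2mh=0.
\end{equation}
Note that $\dim E$ has disappeared from this equation.

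We call a positive constant \emph{admissible} if it is bounded by $(2m)^\kappa$ for some universal $\kappa$. The letters $C,C_1,C_2,\dots$ always denote admissible constants, and $C$ may change from line to line.

\section{A criterion for the gradient bound and its applications}\label{sec:criterion}

\subsection{From the conditional density to the semigroup}
The next result reduces the gradient bound to properties of $h$.

\begin{theorem}\label{th:criterion}
Let $\dim E<\infty$, and assume the following conditions.
\begin{enumerate}[\rm (I)]
\item We have $0\le U\le C(1+z\cdot\partial_zU)$.
\item For every unit vector $w\in E$, we have $|\partial_w\log h|+|Y_w\log h|\le C\sqrt{1+U}$.
\item We have $\E\,U(g_1)\le C$.
\end{enumerate}
Then $|\nabla P_tf|\le CP_t|\nabla f|$ for all $t>0$ and all cylinder functions $f$.
\end{theorem}

The proof follows \cite{BBBC08} in treating a near and a far region separately, with a commutator used in the first. In the far region we use an $L^1$ inequality of the kind called a $U$-bound in \cite{HZ10,IKZ11}. The duality argument in Step~4 goes back to \cite{Led94}. It allows us to absorb the remaining error, so that no Poincar\'e inequality on balls is needed.

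\begin{proof}
We write $\E u$ for $\E u(g_1)$ when $u$ is a function on $G$. Until the last paragraph, we take $f\in C_c^\infty(G)$. Fix $\psi\in C_c^\infty(G)$ with $0\le\psi\le1$ and $\psi=1$ near $0$, and put $\psi_N=\psi\circ\delta_{1/N}$. Then $\psi_N\to1$ pointwise, and $\nabla\psi_N$ and $\hat X_w\psi_N$ tend to zero uniformly.

\smallskip
\paragraph{\it Step 1: A radial function}
Fix a unit vector $w$. With the notation of Lemma~\ref{lemma:Auerbach}, let $\Pi$ be the orthogonal projection onto
$$F=\spn\{v_i,\,v_i',\,\Omega_{\xi_i}w\,:\,1\le i\le m\},\qquad\dim F\le3m,$$
and define $\varrho=\sqrt{1+U+|\Pi x|^2}$. For a unit vector $v$, we have
$$X_vU=(\partial_v\log h)(x,0)-X_v\log h,\qquad Y_vU=-Y_v\log h.$$
Applying (II) at $(x,z)$ and at $(x,0)$, where $U$ vanishes, we get
\begin{equation}\label{eq:rho}
|\nabla\log h|+|Y_w\log h|\le C\varrho,\qquad|\nabla\varrho|+|Y_w\varrho|\le C.
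\end{equation}

For an $E$-valued function $V$, put $\nabla^*V=-p^{-1}\sum_iX_{e_i}(p\langle V,e_i\rangle)$. Then $\E\langle V,\nabla u\rangle=\E[u\nabla^*V]$ for compactly supported Lipschitz functions $u$. A direct computation and \eqref{eq:PDE} give
$$\nabla^*(\Pi x)=|\Pi x|^2-\dim F-\langle\Pi x,\nabla\log h\rangle,\qquad\nabla^*(-\nabla\log h)=2z\cdot\partial_zU-2m.$$
By (II), the first expression is at least $\frac12|\Pi x|^2-C(1+U)$. By (I), the second is at least $U/C-C$. Hence, for a large enough admissible $\Lambda$, the field $V=\Pi x-\Lambda\nabla\log h$ satisfies $\nabla^*V\geq\frac12\varrho^2-C$ and $|V|\le C\varrho$. It follows from \eqref{eq:rho} that $W=V/\varrho$ satisfies
\begin{equation}\label{eq:W}
|W|\le C,\qquad\nabla^*W\geq\tfrac12\varrho-C_1.
\end{equation}

\smallskip
\paragraph{\it Step 2: The far region}
Let $R\geq\max\{1,4C_1\}$ and $c\in\R$. Put $\chi=\chi_0(\varrho/R)$, where $\chi_0$ is a smooth function with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, with $|\chi_0'|\le2$. By \eqref{eq:rho}, we have $|\nabla\chi|+|Y_w\chi|\le C/R$.

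On the support of $u=(1-\chi)|f-c|$, we have $\nabla^*W\geq\varrho/4$. Testing against $u\psi_N$ and using Fatou's lemma, we obtain
\begin{equation}\label{eq:Ubound}
\E[(1-\chi)\varrho|f-c|]\le C\,\E|\nabla u|\le C\,\E|\nabla f|+\frac CR\,\E|f-c|.
\end{equation}
For fixed $x$, the field $Y_w$ is constant in $z$. We integrate by parts in $z$, which is justified by \eqref{eq:rho} and (III), to get
$$\E[(1-\chi)Y_wf]=-\E\big[(f-c)\big((1-\chi)Y_w\log h-Y_w\chi\big)\big].$$
Together with \eqref{eq:rho} and \eqref{eq:Ubound}, this gives
\begin{equation}\label{eq:far}
|\E[(1-\chi)Y_wf]|\le C\,\E|\nabla f|+\frac CR\,\E|f-c|.
\end{equation}

\smallskip
\paragraph{\it Step 3: The near region}
Expanding $\omega(x,w)$ in the basis of Lemma~\ref{lemma:Auerbach}, we have
$$Y_w=\sum_{i=1}^mc_i\,[X_{v_i},X_{v_i'}],\qquad c_i(x)=-\langle x,\Omega_{\xi_i}w\rangle.$$
Here $|c_i|\le\varrho$ and $|\nabla c_i|\le1$. If $v$ is one of the vectors $v_i,v_i'$, then $X_v\log p=-\langle x,v\rangle+X_v\log h$ is bounded by $C\varrho$. For any unit vector $v'$, integration by parts therefore yields
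$$|\E[\chi c_iX_vX_{v'}f]|=\big|\E\big[X_{v'}f\,\big(X_v(\chi c_i)+\chi c_iX_v\log p\big)\big]\big|\le CR^2\,\E|\nabla f|,$$
since $\varrho\le2R$ on the support of $\chi$. Thus $|\E[\chi Y_wf]|\le CR^2\,\E|\nabla f|$.

Now use \eqref{eq:right}, $\hat X_w=X_w-Y_w$ and \eqref{eq:far}, and take the supremum over $w$. After a left translation and a dilation, we find that
\begin{equation}\label{eq:defect}
|\nabla P_tf|(g)\le C_2R^2\,P_t|\nabla f|(g)+\frac{C_2}{R\sqrt t}\,P_t|f-c|(g)
\end{equation}
for all $g\in G$, $t>0$, $c\in\R$ and $R\geq\max\{1,4C_1\}$.

\smallskip
\paragraph{\it Step 4: Absorbing the error}
Let $u\in C_c^\infty(G)$ with $|u|\le1$. By \eqref{eq:right}, (II) and (III),
$$|X_wP_1u(0)|=|\E[u\,\hat X_w\log p]|\le\E|\langle x,w\rangle|+\E|\hat X_w\log h|\le C.$$
Hence $|\nabla P_su|\le C_3/\sqrt s$ on $G$. It\^o's formula for the martingales $r\mapsto P_{t-r}f(gg_r)$ and $r\mapsto P_{t-r}u(gg_r)$ gives
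$$P_t(fu)-P_tf\,P_tu=\int_0^tP_{t-s}\langle\nabla P_sf,\nabla P_su\rangle\,ds.$$
Taking the supremum over $u$, we get
\begin{equation}\label{eq:dual}
P_t|f-P_tf(g)|(g)\le C_3\int_0^tP_{t-s}|\nabla P_sf|(g)\,\frac{ds}{\sqrt s}.
\end{equation}

For $0<t\le1$, define
$$O(t)=\E|f(g_1)-P_tf(g_{1-t})|,\qquad D(t)=\E|\nabla P_tf(g_{1-t})|,\qquad M=\sup_{0<t\le1}\frac{O(t)}{\sqrt t}.$$
The number $M$ is finite, because
$$O(t)\le2\E|f(g_1)-f(g_{1-t})|\le2\sqrt t\,\|\nabla f\|_\infty+t\|\Delta f\|_\infty.$$
Evaluate \eqref{eq:defect}, with $c=P_tf(g)$, and \eqref{eq:dual} at $g=g_{1-t}$ and take expectations. By the Markov property,
$$D(t)\le C_2R^2\,\E|\nabla f|+\frac{C_2}RM,\qquad O(t)\le C_3\int_0^tD(s)\,\frac{ds}{\sqrt s}.$$
It follows that $M\le2C_2C_3(R^2\,\E|\nabla f|+M/R)$. Choosing $R=\max\{1,4C_1,4C_2C_3\}$, we obtain $M\le C\,\E|\nabla f|$, and then
$$|\nabla P_1f(0)|=D(1)\le C\,\E|\nabla f|.$$

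If $f$ is a cylinder function, we apply this to $f\psi_N$ and let $N\to\infty$, using \eqref{eq:right} and dominated convergence. Left translations and dilations give the statement for all points and times.
\end{proof}

\subsection{Logarithmic Sobolev inequalities}
The following consequence of the gradient bound is well known, see e.g.\ \cite{BBBC08}. We include the argument in order to keep track of the constant.

\begin{proposition}\label{prop:LSI}
If $\dim E<\infty$ and \eqref{eq:grad} holds for all cylinder functions, then
$$\Ent\big(f(g_t)^2\big)\le2K^2t\,\E|\nabla f(g_t)|^2.$$
\end{proposition}

\begin{proof}
Let $u=f^2+\varepsilon$ with $\varepsilon>0$. By \eqref{eq:grad} and the Cauchy-Schwarz inequality, we have $|\nabla P_su|^2\le K^2P_su\,P_s(|\nabla u|^2/u)$. It\^o's formula then gives
$$\Ent(u(g_t))=\frac12\int_0^t\E\,\frac{|\nabla P_su|^2}{P_su}(g_{t-s})\,ds\le\frac{K^2t}2\,\E\,\frac{|\nabla u|^2}u(g_t)\le2K^2t\,\E|\nabla f(g_t)|^2.$$
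Let $\varepsilon\to0$.
\end{proof}

\begin{remark}
By the usual linearization and Herbst's argument, \eqref{eq:LSI} implies
$$\Var f(g_t)\le K_m^2t\,\E|\nabla f(g_t)|^2,$$
and $\mathbb P(f(g_t)-\E f(g_t)\geq r)\le\exp(-r^2/(2K_m^2t))$ whenever $|\nabla f|\le1$. These inequalities thus hold on all groups of Theorem~\ref{th:main}.
\end{remark}

\section{Finite dimensional estimates for the stochastic area}\label{sec:finite}

\subsection{Frequencies of the Brownian path}
Conditioned on $B_1=x$, we can write
$$B_t=tx+\sum_{n\geq1}\frac{\sqrt2}{2\pi n}\big(a_n\sin2\pi nt+b_n(1-\cos2\pi nt)\big),$$
where $a_n,b_n$ are independent standard Gaussian vectors in $E$. The area then has the classical expansion
\begin{equation}\label{eq:series}
z_1=\sum_{n\geq1}\frac1{2\pi n}\,\omega(a_n-\sqrt2x,b_n),
\end{equation}
which converges in $L^2$, see e.g.\ \cite{Wik01}. As in that paper, we will use that this sum is Gaussian once the $a_n$ are given. Throughout this section $x$ is fixed, and $\E$ denotes expectation over the $a_n$ and $b_n$.

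Let $S$ be either the set of odd or the set of even positive integers, and let $S'$ be the other one. We write $z_S$ for the part of \eqref{eq:series} with $n\in S$. The variables $z_S$ and $z_{S'}$ are independent. With $A_n=\Omega_\xi^*\Omega_\xi/(2\pi n)^2$, integrating first over $b_n$ and then over $a_n$ gives
\begin{equation}\label{eq:char}
\phi_S(\xi):=\E e^{i\xi\cdot z_S}=\prod_{n\in S}\det(1+A_n)^{-1/2}\exp\big(-\langle A_n(1+A_n)^{-1}x,x\rangle\big).
\end{equation}
Put $\phi=\phi_S\phi_{S'}$. We introduce a Euclidean norm on $Z^*$ by
$$|\xi|_x^2=\|\Omega_\xi\|_{\HS}^2+|\Omega_\xi x|^2,$$
and also write $|\cdot|_x$ for the dual norm on $Z$. By \eqref{eq:series},
\begin{equation}\label{eq:var}
\E(\xi\cdot z_1)^2=\tfrac1{24}\big(\|\Omega_\xi\|_{\HS}^2+2|\Omega_\xi x|^2\big)\le\tfrac1{12}|\xi|_x^2.
\end{equation}

\begin{lemma}\label{lemma:size}
The variable $z_S$ has a density $h_S(x,z)$ that is smooth in $(x,z)$, with bounded derivatives in $z$, and $h=h_S*h_{S'}$ is the convolution in $z$. Moreover:
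\begin{enumerate}[\rm (a)]
\item $\sup_zh_S(x,z)\le e^Ch(x,0)$.
\item The function $r\mapsto U(x,\sqrt r\,z)$ is nondecreasing and concave on $[0,\infty)$.
\item $0\le U(x,z)\le C|z|_x^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $s\geq0$, there are at least $(1+s)/3$ integers $n\in S$ with $n\le2+s$. Hence
$$\sum_{n\in S}\frac{s^2}{(2\pi n)^2+s^2}\geq c_0\frac{s^2}{1+s},\qquad c_0=\frac1{480}.$$
Apply this to the singular values of $\Omega_\xi$, and use $\log(1+y)\geq y/(1+y)$ and $\|\xi\|_*\le|\xi|_x$. From \eqref{eq:char} we obtain
\begin{equation}\label{eq:decay}
-\log\phi_S(\xi)\geq\frac{c_0}2\,\frac{|\xi|_x^2}{1+|\xi|_x}\geq\frac{c_0}2(|\xi|_x-1).
\end{equation}
Derivatives in $x$ only multiply $\phi_S$ by factors of polynomial growth in $\xi$, so the regularity statements follow by Fourier inversion.

\smallskip
(a) Let $\mathbf B$ be the unit ball of $|\cdot|_x$ in $Z^*$. By \eqref{eq:var}, we have $\phi\geq\frac12$ on $\mathbf B$, and $\phi>0$ everywhere. Since $\int e^{-a|\xi|_x}d\xi=m!\,a^{-m}\vol(\mathbf B)$, the bound \eqref{eq:decay} gives
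\begin{equation}\label{eq:moment}
\int e^{c_0|\xi|_x/4}\phi_S(\xi)\,d\xi\le e^{c_0/2}\,m!\,(4/c_0)^m\vol(\mathbf B)\le e^C\int\phi(\xi)\,d\xi.
\end{equation}
Now (a) follows from $h_S\le(2\pi)^{-m}\int\phi_S$ and $h(x,0)=(2\pi)^{-m}\int\phi$.

\smallskip
(b) Given the $a_n$, the variable $z_1$ is a centered Gaussian. Its covariance $\Sigma$ is almost surely nondegenerate, because the vectors $a_n-\sqrt2x$ span $E$. Fourier inversion and Fubini's theorem give
$$h(x,\sqrt r\,z)=\E\big[\det(2\pi\Sigma)^{-1/2}e^{-r\,\Sigma^{-1}z\cdot z/2}\big].$$
This is nonincreasing and log-convex in $r$.

\smallskip
(c) By (b), $U(x,z)$ is nonnegative and bounded by the derivative of $U(x,\sqrt r\,z)$ at $r=0$. This derivative equals
$$\frac{\int(\xi\cdot z)^2\phi(\xi)\,d\xi}{2\int\phi(\xi)\,d\xi}\le|z|_x^2\,\frac{\int|\xi|_x^2\,\phi(\xi)\,d\xi}{2\int\phi(\xi)\,d\xi}.$$
As $\phi\le\phi_S$, the inequality \eqref{eq:moment} says that $e^{c_0|\xi|_x/4}$ has mean at most $e^C$ under the probability density $\phi/\int\phi$. The second moment of $|\xi|_x$ is therefore at most $C$.
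\end{proof}

\subsection{A loop of bounded frequency}
We first look at the basic example.

\begin{example}[Heisenberg group]
For $E=\R^2$ with the standard area form and $x=0$, L\'evy's formula gives $U(0,z)=2\log\cosh\pi z$. Thus $|\partial_zU(0,z)|\le2\pi$. The slope $2\pi$ is the energy per unit area of a loop of the first frequency.
\end{example}

In a general group, adding a loop in a plane also creates area with the components of the path outside that plane. As in \cite{GNS22}, we avoid this interaction by paying for higher frequencies. The number of frequencies we need depends only on $m$.

\begin{theorem}\label{th:loop}
The densities $h_S$ and $h$ are positive, and
$$\|\partial_z\log h_S\|_*\le20\pi m,\qquad\|\partial_z\log h\|_*\le20\pi m.$$
\end{theorem}

\begin{proof}
Fix orthonormal vectors $e_1,e_2\in E$ and put $\zeta=\omega(e_1,e_2)$. We will show that
\begin{equation}\label{eq:shift}
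h_S(x,z+s\zeta)\le e^{20\pi m|s|}h_S(x,z),\qquad z\in Z,\ s\in\R.
\end{equation}
Since such vectors $\zeta$ span $Z$, this implies both claims for $h_S$. The inequality \eqref{eq:shift} is preserved by convolution with $h_{S'}$, so they also follow for $h$.

Let $S_0$ consist of the $4m+1$ smallest elements of $S$. All of them are at most $10m$. For $n\in S_0$, decompose
$$a_n-\sqrt2x=\alpha_{1n}e_1+\alpha_{2n}e_2+a_n^\perp,\qquad b_n=\beta_{1n}e_1+\beta_{2n}e_2+b_n^\perp,$$
with $a_n^\perp,b_n^\perp$ orthogonal to $e_1,e_2$. Condition on these orthogonal parts and on all frequencies outside $S_0$. The vectors $\alpha_1,\alpha_2,\beta_1,\beta_2\in\R^{S_0}$ remain independent Gaussians with identity covariance, not necessarily centered. The conditions
\begin{equation}\label{eq:free}
\sum_{n\in S_0}\frac{u_n}n\,\omega(e_i,b_n^\perp)=0,\qquad\sum_{n\in S_0}\frac{u_n}n\,\omega(a_n^\perp,e_i)=0,\qquad i=1,2,
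\end{equation}
are $4m$ linear equations for $u\in\R^{S_0}$, so we can choose a unit vector $u$ that solves them. Condition also on the components of $\alpha_i$ and $\beta_i$ orthogonal to $u$. What remains random are the four independent normal variables $s_i=\langle\alpha_i,u\rangle$ and $t_i=\langle\beta_i,u\rangle$, each of variance one.

By \eqref{eq:free}, these variables enter $z_S$ only through the sum
$$\sum_{n\in S_0}\frac{\alpha_{1n}\beta_{2n}-\alpha_{2n}\beta_{1n}}{2\pi n}\,\zeta.$$
The coefficient of $\zeta$ is $\sigma(s_1t_2-s_2t_1)$ plus an affine function of $(s_1,s_2,t_1,t_2)$, where
$$\sigma=\sum_{n\in S_0}\frac{u_n^2}{2\pi n}\geq\frac1{20\pi m}.$$
Shifting the four variables by constants removes the linear part. After an orthogonal change of variables, we get
$$z_S=\zeta_0+\sigma\big(\tfrac12|V_1|^2-\tfrac12|V_2|^2\big)\zeta,$$
where $\zeta_0$ is constant and $V_1,V_2$ are independent Gaussian vectors in $\R^2$ with identity covariance. For $\lambda\geq0$,
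$$\E e^{-\lambda|V_j|^2/2}=\frac1{1+\lambda}\exp\Big(-\frac{|\E V_j|^2}2\,\frac\lambda{1+\lambda}\Big).$$
So $\frac12|V_j|^2$ is distributed as the sum of a standard exponential variable and an independent compound Poisson variable. The difference of two independent standard exponential variables has density $\frac12e^{-|y|}$.

It follows that the conditional law of $z_S$ is that of $\sigma L\zeta$ plus an independent vector, where $L$ has density $\frac12e^{-|y|}$. Translating this law by $s\zeta$ therefore changes the measure of any set by a factor of at most $e^{|s|/\sigma}\le e^{20\pi m|s|}$. This bound does not depend on the conditioning. Integrating it and using the continuity of $h_S$, we obtain \eqref{eq:shift}.
\end{proof}

\subsection{Dimension-free inequalities}
We now deduce the conditions (I) and (II) of Theorem~\ref{th:criterion}. For the first one, we compare $U$ with the convex function
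$$\mathcal R(z)=\max\{\xi\cdot z-|\xi|_x^2\,:\,\|\xi\|_*\le1\}.$$

\begin{proposition}\label{prop:growth}
We have $\mathcal R(z)-C\le U(x,z)\le C\mathcal R(z)$, and $U\le C(1+z\cdot\partial_zU)$.
\end{proposition}

\begin{proof}
\emph{Lower bound.} Let $\|\xi\|_*\le1$, so that $4A_n\le\pi^{-2}$. The computation leading to \eqref{eq:char} gives
$$\log\E e^{2\xi\cdot z_S}=\sum_{n\in S}\Big(-\tfrac12\log\det(1-4A_n)+\langle4A_n(1-4A_n)^{-1}x,x\rangle\Big)\le|\xi|_x^2.$$
We apply the Cauchy-Schwarz inequality to the convolution $h=h_S*h_{S'}$. With Lemma~\ref{lemma:size}(a), this gives
$$e^{\xi\cdot z}h(x,z)\le\prod_{S\in\{\odd,\even\}}\Big(\sup h_S(x,\cdot)\ \E e^{2\xi\cdot z_S}\Big)^{1/2}\le e^{C+|\xi|_x^2}\,h(x,0).$$
Hence $U\geq\mathcal R-C_4$.

\smallskip
\emph{Upper bound.} Let $\xi_0$ be the maximizer in the definition of $\mathcal R(z)$. Let $z'\in Z$ be the differential of $|\cdot|_x^2$ at $\xi_0$, and put $z''=z-z'$. Then $|z'|_x=2|\xi_0|_x$ and $\xi_0\cdot z'=2|\xi_0|_x^2$. Maximality gives $(\xi-\xi_0)\cdot z''\le0$ whenever $\|\xi\|_*\le1$, that is, $\xi_0\cdot z''=\|z''\|$. Therefore
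$$\mathcal R(z)=\tfrac14|z'|_x^2+\|z''\|.$$
By Theorem~\ref{th:loop} and Lemma~\ref{lemma:size}(c),
$$U(x,z)\le U(x,z')+20\pi m\|z''\|\le C_5\mathcal R(z),$$
where we may assume that $C_5\geq1$.

\smallskip
\emph{Radial derivative.} Put $\lambda=2C_5$. Since $\mathcal R$ is convex and $\mathcal R(0)=0$,
$$U(x,\lambda z)\geq\lambda\mathcal R(z)-C_4\geq2U(x,z)-C_4.$$
The function $\ell(r)=U(x,\sqrt r\,z)$ is concave and nondecreasing by Lemma~\ref{lemma:size}(b). Thus
$$U(x,z)-C_4\le\ell(\lambda^2)-\ell(1)\le\lambda^2\ell'(1)=\tfrac12\lambda^2\,z\cdot\partial_zU.$$
As $z\cdot\partial_zU\geq0$, the last claim follows.
\end{proof}

The next estimate has the form of Hamilton's logarithmic gradient bound \cite{Ham93}. To prove it, we differentiate one half of the frequencies and let the resulting vertical derivative fall on the other half, where Theorem~\ref{th:loop} applies.

\begin{proposition}\label{prop:Hamilton}
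For every unit vector $w\in E$, we have
$$|\partial_w\log h|+|Y_w\log h|\le C\sqrt{1+U}.$$
\end{proposition}

\begin{proof}
Fix $(x,z)$. For a function $T$ of the variables $(a_n,b_n)_{n\in S}$, define
$$\E_S[T]=\frac{\E[T\,h_{S'}(x,z-z_S)]}{h(x,z)}.$$
This is the expectation with respect to a probability measure, whose density is at most $e^{C+U(x,z)}$ by Lemma~\ref{lemma:size}(a). Let $N$ be a standard Gaussian vector of dimension at most $m$ that depends only on these variables. Then $\E e^{|N|^2/4}\le2^{m/2}$, so Jensen's inequality gives $\E_S|N|^2\le2m+4(C+U)$. In particular,
\begin{equation}\label{eq:posterior}
\E_S|N|\le C\sqrt{1+U}.
\end{equation}

Put $\eta_S=(\partial_z\log h_{S'})(x,z-z_S)$. Then $\E_S[\eta_S]=\partial_z\log h(x,z)$, and $\|\eta_S\|_*\le20\pi m$ by Theorem~\ref{th:loop}. Let $Q$ be the orthogonal projection onto $\{\Omega_\xi w:\xi\in Z^*\}$, a space of dimension at most $m$. For every $y\in E$,
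\begin{equation}\label{eq:Q}
|\eta_S\cdot\omega(w,y)|=|\langle\Omega_{\eta_S}w,Qy\rangle|\le20\pi m\,|Qy|.
\end{equation}

By \eqref{eq:series}, the derivative of $z_S$ with respect to $x$ in the direction $w$ is $-\sqrt2\,\omega(w,y_S)$, where $y_S=\sum_{n\in S}b_n/(2\pi n)$. Differentiating $\phi=\phi_S\phi_{S'}$ in $x$ and inverting the Fourier transform, we get
$$\partial_w\log h=\sqrt2\sum_{S\in\{\odd,\even\}}\E_S[\eta_S\cdot\omega(w,y_S)].$$
The vector $y_S$ is a standard Gaussian vector multiplied by a number smaller than one. The bound for $\partial_w\log h$ thus follows from \eqref{eq:Q} and \eqref{eq:posterior}.

For the second bound, let $S$ be the set of odd integers. Gaussian integration by parts in $b_1$ in the direction $w$ gives
$$\E_S\langle b_1,w\rangle=-\frac1{2\pi}\,\E_S[\eta_S\cdot\omega(a_1-\sqrt2x,w)].$$
Since $\E_S[\eta_S]\cdot\omega(x,w)=Y_w\log h$, this can be written as
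$$\sqrt2\,Y_w\log h=2\pi\,\E_S\langle b_1,w\rangle+\E_S[\eta_S\cdot\omega(a_1,w)].$$
Both terms are bounded by $C\sqrt{1+U}$, again by \eqref{eq:Q} and \eqref{eq:posterior}.
\end{proof}

\section{Heat kernel measures over Hilbert spaces}\label{sec:Hilbert}

\subsection{Approximation by projections}
Let $E$ be infinite dimensional. Fix a cylinder function $f$ as in \eqref{eq:cyl} and a vector $w\in E$. Choose finite dimensional subspaces $E_1\subseteq E_2\subseteq\cdots$ with dense union, such that $E_1$ contains $w,w_1,\dots,w_l$ and $\omega(E_1,E_1)$ spans $Z$. Let $\Pi_N$ be the orthogonal projection onto $E_N$. The group $G_N=E_N\times Z$ has the Brownian motion $g_t^N=(\Pi_NB_t,z_t^N)$, where $z_t^N$ is the area of $\Pi_NB$. We write $\nabla^N$ for its horizontal gradient.

\begin{lemma}\label{lemma:proj}
As $N\to\infty$, we have the following convergences in $L^2$:
$$f(g_t^N)\to f(g_t),\qquad\nabla^Nf(g_t^N)\to\nabla f(g_t),\qquad\hat X_wf(g_t^N)\to\hat X_wf(g_t).$$
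\end{lemma}

\begin{proof}
Put $R_\xi^N=\Omega_\xi-\Pi_N\Omega_\xi\Pi_N$. Since $\Omega_\xi$ is Hilbert-Schmidt, $\|R_\xi^N\|_{\HS}\to0$. We have
$$\E|\xi\cdot(z_t-z_t^N)|^2=\frac{t^2}8\|R_\xi^N\|_{\HS}^2,\qquad\E|R_\xi^NB_t|^2=t\|R_\xi^N\|_{\HS}^2.$$
Moreover, $\langle\Pi_NB_t,w_j\rangle=\langle B_t,w_j\rangle$, and $\Phi$ and its first derivatives are bounded and continuous. This gives the first claim. The second follows by expanding $\partial_z\Phi$ in a basis of $Z^*$ in \eqref{eq:cylgrad}, noting that $\nabla^Nf$ is given by the same formula with $\Pi_N\Omega_\xi\Pi_N$ in place of $\Omega_\xi$. The third is proved in the same way.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}
Suppose first that $\dim E<\infty$. We check the conditions of Theorem~\ref{th:criterion}. Condition (I) follows from Lemma~\ref{lemma:size}(c) and Proposition~\ref{prop:growth}. Condition (II) is Proposition~\ref{prop:Hamilton}. By Lemma~\ref{lemma:size}(c) and \eqref{eq:var},
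$$\E[U(g_1)\mid B_1=x]\le C\,\E[\,|z_1|_x^2\mid B_1=x]\le\frac{Cm}{12},$$
which gives (III). Hence \eqref{eq:main} holds with an admissible constant $K_m$, and \eqref{eq:LSI} follows from Proposition~\ref{prop:LSI}.

Now let $\dim E=\infty$, and let $w$ be a unit vector. Every $G_N$ has a second layer of dimension $m$, so the finite dimensional case and \eqref{eq:right} give
$$|\E\,\hat X_wf(g_t^N)|\le K_m\E|\nabla^Nf(g_t^N)|,\qquad\Ent\big(f(g_t^N)^2\big)\le2K_m^2t\,\E|\nabla^Nf(g_t^N)|^2.$$
By Lemma~\ref{lemma:proj}, we can let $N\to\infty$. The second inequality becomes \eqref{eq:LSI}. Taking the supremum over $w$ in the first, we get \eqref{eq:main} at the identity. Applying this to the left translates of $f$ gives \eqref{eq:main} on all of $G$. \qed

\subsection{Second layers of large dimension}
The dimension of $Z$ entered our proof through the number of equations in \eqref{eq:free}. We end by showing that some dependence on it is unavoidable. Let $G^2(\R^k)$ be the free group of step two, where $E=\R^k$, $Z=\bigwedge^2\R^k$ and $\omega(x,y)=x\otimes y-y\otimes x$. Here $m=k(k-1)/2$.

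\begin{proposition}\label{prop:free}
Let $k\geq4$. On $G^2(\R^k)$, any constant $K$ in \eqref{eq:grad} satisfies $K\geq\sqrt{k/24}$. Any constant $K'$ such that $\Var f(g_1)\le K'\,\E|\nabla f(g_1)|^2$ for all cylinder functions satisfies $K'\geq k/96$.
\end{proposition}

\begin{proof}
Put $\X=z+\frac12x\otimes x$. Then $X_w\X=x\otimes w$ and $\hat X_w\X=w\otimes x$, and $\X_{ij}(g_1)=\int_0^1B^i\circ dB^j$. Consider the polynomial
$$f=x_1-\frac1k\sum_{i=1}^kx_i\X_{i1}.$$
Both inequalities extend to polynomials, by multiplying with the cutoff functions $\psi_N$ from the proof of Theorem~\ref{th:criterion}. We compute
$$X_{e_j}f=\Big(1-\frac{|x|^2}k\Big)\delta_{j1}-\frac{\X_{j1}}k,\qquad\hat X_{e_1}f=1-\frac{3x_1^2}{2k}.$$
In what follows, all functions are evaluated at $g_1$. We have $\E\X_{11}^2=\frac34$ and $\E\X_{j1}^2=\frac12$ for $j\neq1$, so
$$\E|\nabla f|^2\le\frac4k+\frac2{k^2}\Big(\frac{k-1}2+\frac34\Big)\le\frac6k.$$
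On the other hand, $\E\hat X_{e_1}f\geq\frac12$, and the first claim follows from \eqref{eq:right}. Since $\E[\X_{i1}\mid B_1=x]=\frac12x_ix_1$, we also have $\E[x_1f]=\frac12-\frac1k\geq\frac14$. As $x_1$ is centered with variance one, $\Var f\geq\frac1{16}$. This gives the second claim.
\end{proof}

\begin{remark}
Let $E$ be an infinite dimensional Hilbert space and let $G^2(E)$ be the free group of step two over $E$, as in \cite{GNS22}. Every $k$-dimensional subspace of $E$ defines a homomorphism onto $G^2(\R^k)$, which preserves Brownian motion and the length of horizontal gradients. By Proposition~\ref{prop:free}, the functions that factor through these homomorphisms satisfy neither the gradient bound nor the Poincar\'e inequality with a common finite constant. The logarithmic Sobolev inequality then fails as well. Thus the assumption $m<\infty$ cannot be dropped from Theorem~\ref{th:main}.
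\end{remark}

\end{document}
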